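\documentclass[letterpaper,10pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\upd}{\,\mathrm{d}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\tc}{\widetilde{c}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vt}{\vartheta}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Var}{Var}

\title[Dispersive estimates on polyhedral domains]{Dispersive estimates and a method of images on three-dimensional polyhedral domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

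\begin{document}

\begin{abstract}
We prove $L^1\to L^\infty$ dispersive estimates, at the Euclidean rate, for the Schr\"odinger and wave equations on arbitrary polyhedral domains in $\RR^3$ with Dirichlet or Neumann conditions. They hold for all time on polyhedral cones and for short times on polyhedra. We also show that the wave propagator $\sin(t\sqrt\Delta)/\sqrt\Delta$ is bounded on $L^\infty$. The main result is that the method of images survives at every polyhedral corner: the kernel of a function of the Laplacian is a superposition of the corresponding Euclidean kernels against signed measures of uniformly bounded variation. The measures come from an exact formula for waves diffracted by several edges in succession. The wave diffracted by the vertex is recovered from these by means of the heat flow on the cross section.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

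Let $\Omega\subset\RR^3$ be a polyhedral domain. By this we mean a connected open set of one of two kinds. A \emph{polyhedron} is the interior of a finite union of closed tetrahedra, and a \emph{polyhedral cone} is the interior of a finite union of closed trihedral cones with apex at the origin. We assume nothing about convexity or about the angles. Each face carries either the Dirichlet or the Neumann condition, and $\Delta\geq0$ is the operator defined by the form $\int|\nabla u|^2$ on the functions in $H^1(\Omega)$ that vanish on the Dirichlet faces. We study the equations
\begin{equation}
(D_t+\Delta)u=0\qquad\text{and}\qquad(\partial_t^2+\Delta)u=0,
\end{equation}
where $D_t=\frac1i\partial_t$.

Our subject is the dispersive estimate
\begin{equation}\label{eq:disp}
\|e^{-it\Delta}f\|_{L^\infty(\Omega)}\leq C|t|^{-3/2}\|f\|_{L^1(\Omega)}
\end{equation}
and its relatives. On $\RR^3$ it is read off from the fundamental solution, and it implies the Strichartz estimates; see Keel and Tao \cite{KT}. The method of images extends it to the chambers of finite reflection groups. On a general polyhedral cone the edges and the vertex diffract, and the question is whether diffracted waves can focus.

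In two dimensions they cannot. Ford \cite{Ford} proved the analogue of \eqref{eq:disp} on flat cones. From this Blair, Ford, Herr, and Marzuola \cite{BFHM} derived Strichartz estimates on polygons, and the wave equation, spectral clusters, and exterior polygons were then treated in \cite{BFM1,BFM2,BMW}. These works depend on the cross section of a planar corner being an interval or a circle, whose spectrum is explicit.

In three dimensions the cross section is a spherical polygon. Its spectrum is unknown, and a wave may be diffracted by several edges arbitrarily close to the vertex. Strichartz estimates for cones with \emph{smooth} cross section are due to Zhang and Zheng \cite{ZZ}. Dispersive estimates for such cones were obtained by Jia and Zhang \cite{JZ} when the conjugate radius of the cross section exceeds $\pi$. A spherical polygon is not smooth, and its conjugate points occur at distance exactly $\pi$. Diffraction theory provides asymptotic descriptions of the waves produced by such corners \cite{Smy,Shanin,AP}, but we know of no bound for the total field that is uniform in the source and the observer.

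Our first result is the following. Fix $\beta\in\mathcal C_c^\infty((\frac12,2))$.

\begin{theorem}\label{thm:domains}
\textup{(a)} Let $\Omega$ be a polyhedral cone. Then \eqref{eq:disp} holds for all $t\neq0$. Moreover, for all $t\ne0$, $\lambda>0$, and $1\leq p\leq\infty$,
\begin{align}
\big\|e^{-it\sqrt\Delta}\beta(\sqrt\Delta/\lambda)f\big\|_{L^\infty(\Omega)}&\leq C\lambda^2|t|^{-1}\|f\|_{L^1(\Omega)},\label{eq:wave}\\
\Big\|\frac{\sin (t\sqrt\Delta)}{\sqrt\Delta}f\Big\|_{L^p(\Omega)}&\leq C|t|\,\|f\|_{L^p(\Omega)},\label{eq:kirchhoff}
\end{align}
and the Green function satisfies, uniformly in $z\in\CC\setminus[0,\infty)$,
\begin{equation}\label{eq:green}
|(\Delta-z)^{-1}(x,y)|\leq C|x-y|^{-1}.
\end{equation}

\textup{(b)} Let $\Omega$ be a polyhedron. There is $\delta>0$ such that \eqref{eq:wave} and \eqref{eq:kirchhoff} hold for $|t|\leq\delta$ and $\lambda\geq1$, and such that
\begin{equation}\label{eq:semiclassical}
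\big\|e^{-it\Delta}\beta(\sqrt\Delta/\lambda)f\big\|_{L^\infty(\Omega)}\leq C|t|^{-3/2}\|f\|_{L^1(\Omega)}\qquad\text{for }|t|\leq\delta/\lambda,\ \lambda\geq1 .
\end{equation}
\end{theorem}

\begin{remark}
The exponents are those of $\RR^3$, and data concentrated near an interior point show that they cannot be improved. Flatness is essential. The wave dispersive estimate loses a power inside strictly convex domains \cite{ILP}, and \eqref{eq:disp} fails on the cone over a round sphere of any radius less than $1$ \cite{Taira}.
\end{remark}

\begin{remark}\label{rem:strichartz}
Let $p\geq2$ and $\frac2p+\frac3q=\frac32$. By \cite{KT}, Theorem \ref{thm:domains} gives the global $L^2\to L^p_tL^q_x$ Strichartz estimates on polyhedral cones. On polyhedra it gives the counterpart of the theorem of \cite{BFHM},
\begin{equation}\label{eq:strichartz}
\|e^{-it\Delta}f\|_{L^p([-T,T];L^q(\Omega))}\leq C_T\|(1+\Delta)^{\frac1{2p}}f\|_{L^2(\Omega)} .
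\end{equation}
\end{remark}

\begin{remark}
The Schr\"odinger dispersive estimate passes to products, and so it holds on $\RR^k\times\Omega$ for every polyhedral cone $\Omega$. This covers, for instance, four impenetrable particles of arbitrary masses on a line. We do not settle the case of general polyhedral cones in $\RR^n$, $n\geq4$. The formula of Section \ref{sec:means} uses that the cross section is a surface.
\end{remark}

As in \cite{BFHM}, we remove the boundary by gluing copies of $\Omega$. The resulting space is locally a metric cone $C(Y)=(0,\infty)_r\times Y_\theta$ over a closed spherical surface $Y$ with conical singularities; see Section \ref{sec:cones}. For an even Schwartz function $F$, let $k_F(|x-y|)$ be the kernel of $F(\sqrt\Delta)$ on $\RR^3$. The main result of the paper is then the following method of images.

\begin{theorem}\label{thm:images}
Let $Y$ be a spherical surface with conical singularities. For each pair of regular points $\theta,\theta'\in Y$ there is a signed measure $\mu_{\theta,\theta'}$ on $(-\infty,1]$, with total variation
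\begin{equation}\label{eq:mass}
\|\mu_{\theta,\theta'}\|\leq C_Y,
\end{equation}
such that for every even Schwartz function $F$ the kernel of $F(\sqrt\Delta)$ on $C(Y)$, at $x=(r,\theta)$ and $y=(r',\theta')$, is
\begin{equation}\label{eq:images}
\int k_F\big(\rho(c)\big)\upd\mu_{\theta,\theta'}(c),\qquad \rho(c)=\sqrt{r^2+r'^2-2rr'c}.
\end{equation}
On the support of $\mu_{\theta,\theta'}$ one has $\rho(c)\geq\dist(x,y)$.
\end{theorem}

The part of $\mu_{\theta,\theta'}$ in $c>-1$ describes the waves that have not met the vertex. We write it exactly, as a finite sum over broken geodesics of $Y$, in which each diffraction is an integral over rotations through imaginary angles. Formulas of this shape go back to Sommerfeld for one diffraction. For several diffractions in the plane they were found by \v{S}\v{t}ov\'{\i}\v{c}ek \cite{Sto}; see also \cite{HT}, and \cite{FHH} for the microlocal structure of double diffraction.

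Where shadow boundaries overlap, our formula becomes a multiple Hilbert integral, and such integrals may diverge logarithmically \cite{Fef,CWW}. Ours do not, because of an inequality reflecting the order in which the edges are met. This bounds the distribution function of the measure, and o-minimality turns that bound into one on its variation.

The part in $c<-1$ is the wave diffracted by the vertex. In that region the problem is elliptic, an observation that Keller and Blank \cite{KB} exploited for wedges. We show that this part is controlled by the variation in time of a heat flow on $Y$ whose initial value is the total mass of the first part. Consequently we never have to follow a wave through a conjugate point, and we need no information on the spectrum of $Y$.

\section{Cones over spherical surfaces with conical singularities}\label{sec:cones}

In this section we describe the model spaces and their relation to polyhedral domains.

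\begin{definition}
A \emph{spherical surface with conical singularities} is a closed, connected, oriented surface $Y$ obtained from finitely many convex geodesic triangles of the unit sphere by gluing their sides isometrically in pairs.
\end{definition}

After subdividing, we assume that the triangulation is simplicial. Let $V$ be the set of its vertices, and call the points of $Y_0=Y\setminus V$ regular. Near $v\in V$ the metric is $\mathrm d\ell^2+\sin^2\!\ell\upd\vt^2$ with $\vt\in\RR/2\pi a_v\ZZ$. Any $a_v>0$ is allowed, including $a_v=1$. The cone $C(Y)$, with metric $\mathrm dr^2+r^2\mathrm g_Y$, is flat away from the edges $(0,\infty)\times V$.

All Laplacians on singular spaces are Friedrichs extensions from smooth functions supported in the regular part. Rescaling $\vt$ near each vertex shows that $Y$ is bi-Lipschitz equivalent to a smooth surface. Hence $\Delta_Y$ has discrete spectrum and continuous eigenfunctions. We write the eigenvalues as
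\[
\Delta_Y\varphi=\nu(\nu+1)\varphi,\qquad\nu\geq0 .
\]
Implicit constants may depend on $Y$, or on $\Omega$ and $\beta$.

Given a polyhedral domain $\Omega$, divide it into tetrahedra or trihedral cones meeting face to face, and take four copies $\Omega_{ij}$, $i,j\in\ZZ/2\ZZ$, with orientation $(-1)^{i+j}$. Within each copy, glue the cells along their common faces. Then glue each Dirichlet face of $\Omega_{ij}$ to its copy in $\Omega_{i+1,j}$, and each Neumann face to its copy in $\Omega_{i,j+1}$. Call the result $X$. If $\Omega$ is a cone, $X$ is a finite disjoint union of cones $C(Y)$. If $\Omega$ is a polyhedron, $X$ is compact and is covered by finitely many open sets, each isometric to a neighborhood of the tip of some $C(Y)$.

The edges of $X$ have zero capacity, so the form domain of its Laplacian consists of the piecewise $H^1$ functions with matching traces on the faces. Extending $f$ by $(-1)^if$ on $\Omega_{ij}$ therefore intertwines the Laplacians of $\Omega$ and $X$. The projection $X\to\overline\Omega$ does not increase distances. It is thus enough to prove Theorem \ref{thm:domains} on $X$.

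We next recall the wave kernel on a cone from Cheeger and Taylor \cite{CT}; see also \cite[Ch.~8, \S8]{Taylor}. With $P_\nu$ and $Q_\nu$ the Legendre functions, set
\begin{equation}\label{eq:w}
w_\nu(c)=\begin{cases}0,&c>1,\\ P_\nu(c),&-1<c\leq1,\\ -\frac2\pi\sin(\pi\nu)\,Q_\nu(-c),&c<-1.\end{cases}
\end{equation}
For $t>0$, the operator $\sin(t\sqrt\Delta)/\sqrt\Delta$ on $C(Y)$ maps $g(r)\varphi(\theta)$ to
\begin{equation}\label{eq:CT}
\varphi(\theta)\int_0^\infty\frac1{2rr'}\,w_\nu\Big(\frac{r^2+r'^2-t^2}{2rr'}\Big)\,g(r')\,r'^2\upd r' .
\end{equation}

Finally we describe the paths that waves follow on $Y$. A \emph{leg} is a geodesic arc of positive length whose interior lies in $Y_0$. A \emph{ray} from $\theta\in Y_0$ to $\theta'\in Y_0$ is a chain of $m+1\geq1$ legs joining in succession the points
\[
\theta=v_0,\quad v_1,\dots,v_m\in V,\quad\theta',
\]
with lengths $\ell_0,\dots,\ell_m$ and total length $L<\pi$. When $\theta'=\theta$ we also count the constant ray. For $1\leq j\leq m$ we put $a_j=a_{v_j}$ and $t_j=\ell_0+\dots+\ell_{j-1}$. We let $\vt_j\in\RR/2\pi a_j\ZZ$ be the counterclockwise angle at $v_j$ from the incoming leg to the outgoing leg, both regarded as issuing from $v_j$. Thus $\vt_j\equiv\pi$ means that the ray is a limit of geodesics passing to the right of $v_j$, and $\vt_j\equiv-\pi$ means the same on the left. The \emph{type} of a ray is the sequence of open cells of the triangulation that it visits.

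\begin{lemma}\label{lem:types}
There are finitely many types, and there is at most one ray of each type from $\theta$ to $\theta'$. The set of pairs $(\theta,\theta')$ for which it exists is semialgebraic, and $\ell_j$, $\vt_j$ are globally subanalytic functions on this set.
\end{lemma}

\begin{proof}
There is $\delta>0$ such that every arc of length $\delta$ lies in the open star of a vertex. Legs joining two vertices therefore have length at least $\delta$. A short geodesic arc in the star of $v$ is either radial, or turns monotonically about $v$ through an angle less than $\pi$. In both cases it meets a bounded number of cells, and so the number of types is finite.

Given the type, unfold onto $\sph^2$ the triangles met by a leg. The leg becomes the unique minor great circle arc between the unfolded endpoints. The requirement that this arc meet the prescribed cells is semialgebraic, and lengths and angles are given by inverse trigonometric functions.
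\end{proof}

\section{Dispersive estimates}\label{sec:dispersive}

In this section we reduce both theorems to a statement about $Y$, whose proof occupies the remaining sections. Let $\mathbf P(c)$ be the operator on $L^2(Y)$ which multiplies each eigenfunction by $P_\nu(c)$. On the round sphere it averages over circles of radius $\arccos c$.

\begin{proposition}\label{prop:link}
\textup{(i)} There are signed measures $\mu_{\theta,\theta'}$ satisfying \eqref{eq:mass}, supported in $c\leq\cos\min(\pi,\dist_Y(\theta,\theta'))$, such that
\begin{equation}\label{eq:modes}
\int_Y\Big(\int k\upd\mu_{\theta,\theta'}\Big)\varphi(\theta')\upd\theta'=2\pi\varphi(\theta)\int k(c)\,w_\nu(c)\upd c
\end{equation}
for every eigenfunction $\varphi$ and every bounded Borel function $k$.

\textup{(ii)} The operators $\mathbf P(c)$, $0<c<1$, are uniformly bounded on $L^\infty(Y)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{thm:images}]
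The radial Fourier transform on $\RR^3$ reads
\[
F(\zeta)=\int_0^\infty4\pi t\,k_F(t)\frac{\sin t\zeta}\zeta\upd t .
\]
Insert this in \eqref{eq:CT} and substitute $t=\rho(c)$, so that $t\upd t=-rr'\upd c$. We find that on functions $g(r)\varphi(\theta)$ the operator $F(\sqrt\Delta)$ has the radial kernel $2\pi\int k_F(\rho(c))w_\nu(c)\upd c$. By \eqref{eq:modes}, the bounded kernel \eqref{eq:images} acts in the same way. Such functions span a dense subspace, so the two operators agree. The support statement follows from the formula for the distance on a cone.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:domains}]
Theorem \ref{thm:images} gives
\begin{equation}\label{eq:transfer}
\|F(\sqrt\Delta)\|_{L^1(C(Y))\to L^\infty(C(Y))}\leq C_Y\|k_F\|_{L^\infty}.
\end{equation}
Taking $F(\zeta)=e^{-z\zeta^2}$ and letting $z\to it$ from the right half plane gives \eqref{eq:disp}. Taking $F(\zeta)=e^{-it|\zeta|}\beta(|\zeta|/\lambda)$ gives \eqref{eq:wave}. The Laplace transform in time of \eqref{eq:images} for the heat kernel shows that $(\Delta+\kappa^2)^{-1}$ has kernel
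\[
\int\frac{e^{-\kappa\rho(c)}}{4\pi\rho(c)}\upd\mu_{\theta,\theta'}(c)
\]
for $\kappa>0$, and hence for $\operatorname{Re}\kappa>0$ by analyticity. This gives \eqref{eq:green}.

By self-adjointness and interpolation, it suffices to prove \eqref{eq:kirchhoff} for $p=\infty$ and $t>0$. By approximation we may take $f$ to be a finite sum of terms $g(r)\varphi(\theta)$ with $g\in\mathcal C_c(0,\infty)$. Split the integral in \eqref{eq:CT} according to the sign of $c=(r^2+r'^2-t^2)/2rr'$. By Proposition \ref{prop:link}(ii), the part where $c>0$ is bounded by a multiple of
\[
\|f\|_{L^\infty}\int_{|r-t|}^{r+t}\frac{r'}{2r}\upd r'=t\|f\|_{L^\infty}.
\]
Where $c\leq0$ we have $r'\leq t$ and $\mathrm dc/\mathrm dr'=(r'-rc)/rr'>0$. We use $c$ as the variable there. By \eqref{eq:modes}, this part equals
\[
\frac1{4\pi}\int_Y\int_{c\leq0}\frac{r'^2}{r'-rc}\,f(r',\theta')\upd\mu_{\theta,\theta'}(c)\upd\theta',\qquad r'=r'(c),
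\]
when $t>r$, and it is absent otherwise. Since $r'^2/(r'-rc)\leq t$, it is $O(t\|f\|_{L^\infty})$. This proves (a).

Now let $X$ be compact, and choose $\delta_0$ so that every ball of radius $2\delta_0$ lies in one of the conic charts. By finite speed of propagation, \eqref{eq:kirchhoff} holds on $X$ for $|t|\leq\delta_0$, and \eqref{eq:transfer} holds on $X$ when $\widehat F$ is supported in $(-\delta_0,\delta_0)$. Choose such an $F$ with $F\geq\mathbf 1_{[-1,1]}$ and dilate it. This gives
\begin{equation}\label{eq:bernstein}
\|\mathbf 1_{[0,\lambda]}(\sqrt\Delta)\|^2_{L^2(X)\to L^\infty(X)}\lesssim\lambda^3,\qquad\lambda\geq1 .
\end{equation}

Put $\delta=\delta_0/16$, and let $F$ be the even multiplier in \eqref{eq:wave} or \eqref{eq:semiclassical}, with $t$ in the stated range. Write $F=F_0+F_1$, where $\widehat F_0$ is $\widehat F$ times a smooth even cutoff supported in $(-\delta_0,\delta_0)$ and equal to $1$ on $[-\delta_0/2,\delta_0/2]$. For $|s|\geq\delta_0/2$, the phase of the integral defining $\widehat F(s)$ has derivative at least $|s|/2$ in absolute value. Integration by parts gives $|F_1(\zeta)|\lesssim(1+|\zeta|)^{-4}$, uniformly in $t$ and $\lambda$. Hence $k_{F_1}=O(1)$, and $F_1(\sqrt\Delta)$ is $O(1)$ from $L^1(X)$ to $L^\infty(X)$ by \eqref{eq:bernstein}. Applying \eqref{eq:transfer} to $F_0$ proves (b).
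\end{proof}

To obtain \eqref{eq:strichartz}, note that \eqref{eq:bernstein} gives the on-diagonal heat kernel bound on $X$. The Littlewood--Paley estimate follows from it as in \cite[\S4]{BFHM}. One then applies \cite{KT} to \eqref{eq:semiclassical} and sums over time intervals and frequencies, as in \cite{BGT} and \cite[\S3]{BFHM}.

\section{An exact formula for spherical means}\label{sec:means}

In this section we construct the part of $\mu_{\theta,\theta'}$ in $c>-1$. Let $\F$ be the space of smooth functions on $[-1,1]$ that vanish near $-1$.

Let $\gamma$ be a ray and $s\in\RR^m$. Define a path $\xi(t)=(\xi_0,\xi_1,\xi_2)$, $0\leq t\leq L$, starting from $\xi(0)=(1,0,0)$. Along the legs it rotates:
\[
\xi_0'=\xi_1,\qquad\xi_1'=-\xi_0,\qquad\xi_2'=0 .
\]
At time $t_j$ it is multiplied by the boost $e^{s_jB}$, where $B\xi=(0,\xi_2,\xi_1)$. Throughout, $\xi_0^2+\xi_1^2-\xi_2^2=1$. Put
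\begin{equation}
c(s)=\xi_0(L),\qquad n(s)=\xi_2(L),\qquad\tc(s)=\max\Big(-1,\min_{0\leq t\leq L}\xi_0(t)\Big).
\end{equation}
Thus $c(s)$ is the cosine of the distance between the ends of a broken geodesic on $\sph^2$ with angles $\pi+is_j$. For $m=1$ it equals $\cos\ell_0\cos\ell_1-\sin\ell_0\sin\ell_1\cosh s$.

While $|\xi_0|<1$ we have $\xi_1^2=1-\xi_0^2+\xi_2^2>\xi_2^2$. So $\xi_1$ cannot change sign, either along a leg or under a boost, and it satisfies $\xi_1\leq-(1-\xi_0^2)^{1/2}$. Hence $\arccos\xi_0$ increases at speed at least $1$ until $\xi_0$ reaches $-1$. It follows that
\begin{equation}\label{eq:causal}
\tc(s)>-1\quad\Longrightarrow\quad\tc(s)=c(s)\leq\cos L .
\end{equation}

For $f\in\F$, the function $f(\tc)$ is therefore smooth in $s$ and in the lengths, and it vanishes when $L$ is close to $\pi$. It also has compact support in $s$, locally uniformly in the lengths. Indeed, on its support $|\xi_0|\leq1$ at all times, so that $|\xi_2|\leq|\xi_1|\leq2/\sin\ell_j$ at both ends of the $j$th leg. At the times $t_j$, the quantity $\xi_1^2-\xi_2^2=1-\xi_0^2$ is bounded below. These two facts bound each $s_j$.

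The diffraction coefficient is Sommerfeld's kernel. For $\eps>0$ let
\begin{equation}\label{eq:sommerfeld}
\D^\eps_a(\vt,s)=\frac1{4\pi a}\Big[\cot\frac{\vt-\pi+\eps+is}{2a}-\cot\frac{\vt+\pi-\eps+is}{2a}\Big],
\end{equation}
and let $\D_a(\vt,\cdot)$ be its limit as $\eps\downarrow0$, a distribution in $s$. It is a smooth function of $\vt+is$ unless $\vt\equiv\pm\pi$. By the Plemelj formula, its one-sided limits in $\vt$ are
\begin{equation}\label{eq:plemelj}
\begin{aligned}
\D_a(\vt-0,\cdot)&=\D_a(\vt,\cdot)-\mathbf 1_{\{\vt\equiv\pi\}}\,\delta(s),\\
\D_a(\vt+0,\cdot)&=\D_a(\vt,\cdot)-\mathbf 1_{\{\vt\equiv-\pi\}}\,\delta(s).
\end{aligned}
\end{equation}
For $f\in\F$ we define
\begin{equation}\label{eq:uf}
T_\gamma(f)=\int_{\RR^m}f(\tc(s))\prod_{j=1}^m\D_{a_j}(\vt_j,s_j)\upd s,\qquad u_f(\theta,\theta')=\sum_\gamma T_\gamma(f),
\end{equation}
where the sum runs over the rays from $\theta$ to $\theta'$. For $m=0$ the term is $f(\cos\ell_0)$. The following bounds are proved in Section \ref{sec:integrals}, independently of the rest of this section.

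\begin{proposition}\label{prop:bounds}
Uniformly in $\theta,\theta'\in Y_0$, and in geodesic segments $I\subset Y_0$ lying in a triangle of $Y$,
\[
|u_f(\theta,\theta')|\lesssim\|f\|_{L^\infty},\qquad\Var_I u_f(\theta,\cdot)\lesssim\|f'\|_{L^1}.
\]
\end{proposition}

Granting this, we identify the operator with kernel $u_f$.

\begin{proposition}\label{prop:formula}
For $f\in\F$, $\theta\in Y_0$, and each eigenfunction $\varphi$,
\begin{equation}\label{eq:formula}
\int_Yu_f(\theta,\theta')\varphi(\theta')\upd\theta'=2\pi\varphi(\theta)\int_{-1}^1f(c)P_\nu(c)\upd c .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\theta$, and let $\mathcal Lf=-((1-c^2)f')'$ be the Legendre operator. The main point is to show that, as distributions in $\theta'\in Y_0$,
\begin{equation}\label{eq:intertwine}
\Delta_Yu_f=u_{\mathcal Lf}.
\end{equation}

We first consider one term, as a function of the polar coordinates $(\ell,\vt)=(\ell_m,\vt_m)$ of $\theta'$, away from $\vt\equiv\pm\pi$. For $m=0$ the identity is the formula for the Laplacian of a radial function. For $m\geq1$ we have $\partial_\vt\D=-i\partial_s\D$ with $s=s_m$. After integration by parts, $\Delta_Y$ therefore acts on $f(\tc)$ as
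\[
-\partial_\ell^2-\cot\ell\,\partial_\ell+(\sin\ell)^{-2}\partial_s^2 .
\]
If $(\xi_0,\xi_1,n)$ is the value of $\xi$ just after the last boost, then $c=\xi_0\cos\ell+\xi_1\sin\ell$, and
\begin{equation}\label{eq:derivatives}
c_{\ell\ell}=-c,\qquad c_\ell^2=1-c^2+n^2,\qquad c_s=n\sin\ell,\qquad c_{ss}=\xi_1\sin\ell .
\end{equation}
Also $\xi_1/\sin\ell-c_\ell\cot\ell=c$. The operator above thus maps $f(c)$ to $-(1-c^2)f''(c)+2cf'(c)$, as required. Trading $\partial_\vt$ for $\partial_s$ shows in addition that the term is smooth up to $\vt\equiv\pm\pi$ from either side, and that
\begin{equation}\label{eq:normal}
\frac1{\sin\ell}\,\partial_\vt T_\gamma(f)=\int i\,n(s)f'(\tc(s))\prod_j\D_{a_j}(\vt_j,s_j)\upd s .
\end{equation}

Next we show that the jumps across shadow boundaries cancel. Fix $\theta'_0\in Y_0$. Rays of length close to $\pi$ do not contribute. By Lemma \ref{lem:types} and compactness, every other ray ending near $\theta'_0$ is close to a ray $\gamma$ ending at $\theta'_0$. It suffices to show that, for each $\gamma$, the sum of the terms close to $\gamma$ is $\mathcal C^1$ across the line containing the last leg of $\gamma$.

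Suppose that $\theta'$ lies to the right of this line. Let $k_0\in\{0,\dots,m\}$ be the least index such that $\vt_j\equiv\pi$ for all $j>k_0$. The rays to $\theta'$ that are close to $\gamma$ are exactly $\gamma_{k_0},\dots,\gamma_m$, where $\gamma_k$ follows $\gamma$ up to $v_k$ and then goes straight to $\theta'$. Indeed, distinct great circles through $v_k$ do not meet again before distance $\pi$, so this last leg must pass to the right of all of $v_{k+1},\dots,v_m$.

Let $T_k$ denote $T_\gamma(f)$ with the kernels of index $j>k$ replaced by $\delta(s_j)$. Setting $s_j=0$ in $\tc$ or $n$ merges the two legs at $v_j$. As $\theta'\to\theta_0'$, the last angle of $\gamma_k$ tends to $\vt_k$ from below. By \eqref{eq:plemelj},
\[
T_{\gamma_k}(f)\to T_k-T_{k-1}\quad(k_0<k\leq m),\qquad T_{\gamma_{k_0}}(f)\to T_{k_0}.
\]
The sum telescopes to $T_m=T_\gamma(f)$. The limit from the left is the same, by the second line of \eqref{eq:plemelj}. By \eqref{eq:normal}, the normal derivatives telescope in the same way, with $inf'(\tc)$ in place of $f(\tc)$; for $k=0$ both $n$ and the normal derivative vanish. This applies at every point of the line near $\theta'_0$, and \eqref{eq:intertwine} follows.

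By Proposition \ref{prop:bounds}, both $u_f$ and $\Delta_Yu_f$ are bounded. Choose cutoffs $\chi_k\in\mathcal C_c^\infty(Y_0)$ with $0\leq\chi_k\leq1$, $\chi_k\to1$, and $\|\nabla\chi_k\|_{L^2}\to0$. Caccioppoli's inequality with these cutoffs gives $\nabla u_f\in L^2$, and then $\chi_ku_f\to u_f$ in $H^1$. So $u_f$ lies in the Friedrichs domain. The functional $\Lambda(f)=\int u_f\varphi$ therefore satisfies
\[
\Lambda\big(\mathcal Lf-\nu(\nu+1)f\big)=0 .
\]

If $f$ is supported close enough to $c=1$, only the short direct ray contributes to $u_f$. In that case \eqref{eq:formula} holds, because the mean of $\varphi$ over a small circle of radius $\ell$ about $\theta$ is $P_\nu(\cos\ell)\varphi(\theta)$. The difference of the two sides of \eqref{eq:formula} is thus a distribution that solves Legendre's equation on $(-1,1)$ and vanishes near $1$. Hence it is zero.
\end{proof}

\section{Uniform bounds for the diffraction integrals}\label{sec:integrals}

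In this section we prove Proposition \ref{prop:bounds} and Proposition \ref{prop:link}(ii). The angles $\vt_j$ may all be close to poles of \eqref{eq:sommerfeld}, the first and last legs may be arbitrarily short, and $L$ may be close to $\pi$. The next lemma is uniform in all these degenerations.

We use the variables $\sigma_j=\tanh(s_j/2)\in(-1,1)$ and put $\Pi(\sigma)=\prod_j(1-\sigma_j^2)$. Fix $p>1$. Call $\kappa\in L^1(-1,1)$ \emph{admissible} if
\[
\sup_{|\sigma|\leq1/2}|\sigma\kappa(\sigma)|+\int_0^{1/2}|\kappa(\sigma)+\kappa(-\sigma)|\upd\sigma+\|\kappa\|_{L^p(|\sigma|>1/2)}\leq1 .
\]
We shall use the Remez inequality of Brudnyi and Ganzburg \cite{BG}: if $P\neq0$ is a real polynomial of degree at most $d$ and $Q\subset\RR^m$ is a box, then
\begin{equation}\label{eq:remez}
\big|\{\sigma\in Q:|P(\sigma)|\leq\tau\sup\nolimits_Q|P|\}\big|\leq C_{m,d}\,\tau^{1/d}|Q| .
\end{equation}

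\begin{lemma}\label{lem:hilbert}
Let $\ell_0,\dots,\ell_m>0$ have sum $L<\pi$, let $-1<c_0<1$, and let $\kappa_1,\dots,\kappa_m$ be admissible. Then for every $W\in\mathcal C^1((-1,1)^m)$,
\[
\Big|\int_{\{\tc>c_0\}}W(\sigma)\prod_j\kappa_j(\sigma_j)\upd\sigma\Big|\leq C_{m,p}\sup\big(|W|+\Pi|\nabla W|\big).
\]
\end{lemma}

\begin{proof}
Normalize the supremum to be $1$. Put $K=\{\tc>c_0\}$ and $A=\cos L-c_0$. By \eqref{eq:causal}, we may assume $A>0$. Since
\begin{equation}\label{eq:boost}
(1-\sigma^2)e^{sB}=(1-\sigma^2)\,\mathrm{Id}+(2\sigma B+2\sigma^2B^2),
\end{equation}
the function $P=\Pi\cdot(c-c_0)$ is a polynomial of degree at most $2m$. By \eqref{eq:causal}, we have $0<P\leq A$ on $K$, and $P=0$ on the boundary of $K$ in $(-1,1)^m$.

Expand $P$ according to the set $S$ of indices at which the second term of \eqref{eq:boost} is chosen, and put $z_j=\sin t_j\sin(L-t_j)$. The empty set contributes $A\Pi$. The set $\{j\}$ contributes $-2z_j\sigma_j^2\prod_{i\neq j}(1-\sigma_i^2)$. Suppose now that $S$ has least element $i$ and greatest element $k>i$. The first factor $B$ acts on $(\cos t_i,-\sin t_i,0)$, and the last is followed by a rotation through $L-t_k$. So $S$ contributes a polynomial divisible by $\sigma_i\sigma_k$, with coefficients $O(\sin t_i\sin(L-t_k))$. Because $t_i<t_k$ and $L<\pi$,
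\[
\sin t_k\sin(L-t_i)-\sin t_i\sin(L-t_k)=\sin L\,\sin(t_k-t_i)\geq0 ,
\]
and therefore
\begin{equation}\label{eq:order}
\sin t_i\sin(L-t_k)\leq\sqrt{z_iz_k}.
\end{equation}
This is where the order of the diffractions enters: the mixed terms of $P$ are controlled by the pure ones.

For dyadic numbers $r_j\leq1$, set
\[
Q=\prod_j[-r_j,r_j],\qquad x_j=r_j(1+z_j/A)^{1/2},\qquad R=\max(1,x_1,\dots,x_m).
\]
On the $j$th axis, $P=A-(A+2z_j)\sigma_j^2$. By \eqref{eq:order}, each monomial of $P$ that contains $\sigma_j$ is $O(Ax_jR^2)$ on $Q$. These two observations give
\begin{equation}\label{eq:Pbounds}
\sup_Q|P|\geq\tfrac12AR^2,\qquad r_j\sup_Q|\partial_jP|\lesssim Ax_jR^2 .
\end{equation}

Call a function an $r$-atom if it is supported in $[-r,r]$ and has $L^p$ norm $O(r^{1/p-1})$. The restriction of an admissible $\kappa$ to $r/2<|\sigma|\leq r$ is an $r$-atom, and its integral $\eta_r$ satisfies $\sum_r|\eta_r|\lesssim1$. We may thus write, with convergence in $L^1$,
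\[
\kappa=\sum_r\kappa^0_r+\sum_r\eta_r\,\frac{\mathbf 1_{[-r,r]}}{2r},
\]
where each $\kappa_r^0$ is an $r$-atom of mean zero. Expand all the $\kappa_j$ in this way. It suffices to prove that, for some $\eta=\eta(m,p)>0$,
\begin{equation}\label{eq:atoms}
\Big|\int_KW\prod_j\alpha_j(\sigma_j)\upd\sigma\Big|\lesssim\prod_{j\in J}\min(x_j,x_j^{-1})^\eta
\end{equation}
whenever each $\alpha_j$ is an $r_j$-atom and those with $j\in J$ have mean zero. Indeed, the right side has a bounded sum over the $r_j$ with $j\in J$, and the remaining sums converge because of the coefficients $\eta_r$.

By H\"older's inequality, $\int_E\prod|\alpha_j|\lesssim(|E|/|Q|)^{1-1/p}$ for $E\subset Q$. Since $|P|\leq A$ on $K$, the bounds \eqref{eq:remez} and \eqref{eq:Pbounds} show that the left side of \eqref{eq:atoms} is bounded by a negative power of $R$.

Next let $j\in J$, and let $\sigma^j$ be $\sigma$ with its $j$th coordinate replaced by $0$. As $\alpha_j$ has mean zero, we may replace $W\mathbf 1_K$ in the integral by
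\[
(W\mathbf 1_K)(\sigma)-(W\mathbf 1_K)(\sigma^j).
\]
If $\mathbf 1_K(\sigma)\neq\mathbf 1_K(\sigma^j)$, then $P$ vanishes between these two points, and so $|P(\sigma)|\lesssim Ax_jR^2$. By \eqref{eq:remez}, this happens on a fraction $O(x_j^{1/2m})$ of $Q$. Also $|W(\sigma)-W(\sigma^j)|\leq r_j/\Pi(\sigma)$. By \eqref{eq:remez} applied to $\Pi$, this is at most $r_j^{1/2}$ outside a fraction $O(r_j^{1/4m})$ of $Q$. Since $r_j\leq x_j$, the left side of \eqref{eq:atoms} is bounded by a positive power of $x_j$ when $x_j\leq1$. A geometric mean of the bounds obtained gives \eqref{eq:atoms}.
\end{proof}

To pass from boundedness to bounded variation we use two results from real geometry. First, suppose that $g(x,\sigma)$ is globally subanalytic, and integrable in $\sigma$ for each $x\in\RR^d$. Then $G(x)=\int g(x,\sigma)\upd\sigma$ is a finite sum of products of globally subanalytic functions and logarithms of such functions \cite{CLR,CM}. Second, these functions are definable in the o-minimal structure $\RR_{\mathrm{an,exp}}$; see \cite{DM}. Hence, as a function of $x_1$, $G$ is monotone on each of finitely many intervals and points partitioning $\RR$, whose number is bounded independently of $x_2,\dots,x_d$. Treating real and imaginary parts separately, we get
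\begin{equation}\label{eq:tame}
\sup_{x_2,\dots,x_d}\Var_{x_1}G\leq C_g\sup|G| .
\end{equation}

For a ray $\gamma$ and $0<\eps<1$, consider
\begin{equation}\label{eq:M}
M^\eps_W(c_0)=\int_{\{\tc>c_0\}}W\prod_j\D^\eps_{a_j}(\vt_j,s_j)\upd s .
\end{equation}
We define this to be $0$ for the finitely many $\eps$ at which one of the kernels has a real pole. We need two weights:
\[
W=1\quad(-1<c_0<1),\qquad W=W_*=\Big(1+\frac{n^2}{1-c_0^2}\Big)^{-1/2}\quad(0<c_0<1).
\]

\begin{lemma}\label{lem:variation}
For both weights, $M_W^\eps$ is uniformly bounded. It has uniformly bounded variation as a function of $c_0$, and as a function of $\ell_m\in(0,\pi-t_m)$. For a fixed type it also has uniformly bounded variation in $\theta'$ along geodesic segments in a triangle, if it is set to $0$ where the type is not realized.
\end{lemma}

\begin{proof}
We first check that $W_*$ is allowed in Lemma \ref{lem:hilbert}. We may assume $\cos L>c_0>0$, so that $\sin t_j\leq(1-c_0^2)^{1/2}$ for all $j$. Expand $\Pi n$ using \eqref{eq:boost}. The empty set contributes $0$, and every other term contains a factor $\sin t_i$. Thus $H=\Pi n/(1-c_0^2)^{1/2}$ is a polynomial with bounded coefficients. Since $W_*=\Pi/(\Pi^2+H^2)^{1/2}$, we get $\Pi|\nabla W_*|\lesssim1$.

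Fix an integer $N>\max_va_v$. Consider the following basic kernels, regarded as densities and transported to the variable $\sigma$:
\[
\D^\eps_a(\vt,s)\mathbf 1_{\{|s|\leq1\}}\upd s,\qquad e^{-|s|/N}\mathbf 1_{\{1<\pm s<s_*\}}\upd s\quad(s_*>1).
\]
The first is a bounded function plus at most two terms $\pm(2\pi)^{-1}(b+is)^{-1}$ with $b\neq0$ real. The even part of $(b+is)^{-1}$ has $L^1$ norm at most $\pi$. The second has density $O((1-|\sigma|)^{1/N-1})$. So both are bounded multiples of admissible kernels if $p$ is close to $1$. Both are globally subanalytic in $\sigma$ and the parameters $\vt\in[0,2\pi a]$, $\eps$, and $\tanh(s_*/2)$.

The set $\{\tc>c_0\}$ and the weights are globally subanalytic in $(\sigma,c_0,\ell_0,\dots,\ell_m)$. If each $\D^\eps$ in \eqref{eq:M} is replaced by a basic kernel, the assertions therefore follow from Lemma \ref{lem:hilbert}, \eqref{eq:tame}, and Lemma \ref{lem:types}.

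For $s>1$ we have
\[
\D^\eps_a(\vt,s)=\int_1^\infty h(\vt,s_*)\,e^{-s/N}\mathbf 1_{\{s<s_*\}}\upd s_*,\qquad h=-\partial_s\big(e^{s/N}\D^\eps_a\big),
\]
and $|h|+|\partial_\vt h|\lesssim e^{-(1/a-1/N)s_*}$. The same holds for $s<-1$. By Lemma \ref{lem:types}, each $\vt_j$ has uniformly bounded variation along the segments in question. So \eqref{eq:M} is a superposition of the basic integrals, with coefficients whose size and variation are integrable. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:bounds}]
Since $f(\tc)=\int_{-1}^1f'(c_0)\mathbf 1_{\{\tc>c_0\}}\upd c_0$, we have
\[
T_\gamma(f)=\lim_{\eps\downarrow0}\int_{-1}^1f'(c_0)M_1^\eps(c_0)\upd c_0 .
\]
Integrating by parts and using the variation in $c_0$ gives the first bound. The variation in $\theta'$ gives the second, because variation is lower semicontinuous under pointwise limits. In both cases we sum over the finitely many types.
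\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:link}\textup{(ii)}]
Let $f\in\mathcal C_c^\infty(0,1)$, and write $\ell=\ell_m$. Where $\tc>-1$, \eqref{eq:derivatives} gives $c_\ell=-(1-c^2+n^2)^{1/2}$, and $n$ does not depend on $\ell$. Hence
\[
f(\tc)=-\partial_\ell\int_0^1\frac{f(c_0)}{(1-c_0^2)^{1/2}}\,W_*\,\mathbf 1_{\{\tc>c_0\}}\upd c_0 .
\]
On the support of $M^\eps_{W_*}(c_0)$ we have $\sin\ell\leq(1-c_0^2)^{1/2}$. By Lemma \ref{lem:variation} and Fatou's lemma,
\[
\int|T_\gamma(f)|\sin\ell\upd\ell\leq\sup_{\eps,c_0}\Var_\ell M^\eps_{W_*}(c_0)\cdot\|f\|_{L^1}\lesssim\|f\|_{L^1}.
\]
For $m=0$ this bound is immediate. Now integrate over the direction of the last leg, and sum over the boundedly many choices of the earlier legs. We obtain $\int_Y|u_f(\theta,\theta')|\upd\theta'\lesssim\|f\|_{L^1}$. By Proposition \ref{prop:formula}, the operator $\int f(c)\mathbf P(c)\upd c$ then has norm $O(\|f\|_{L^1})$ on $L^\infty(Y)$. It remains to let $f$ tend to a point mass, using that $\mathbf P(c)$ is strongly continuous on $L^2(Y)$.
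\end{proof}

\section{The wave diffracted by the vertex}\label{sec:vertex}

In this section we prove Proposition \ref{prop:link}(i), the last remaining step. The tool is the following estimate for the heat flow.

\begin{lemma}\label{lem:heat}
Let $b$ be a measurable function on $Y_0$ with $|b|\leq1$. Suppose that $\Var_Ib\leq1$ for every geodesic segment $I\subset Y_0$ lying in a triangle. Then
\[
\sup_{y\in Y}\int_0^\infty\big|\partial_te^{-t\Delta_Y}b(y)\big|\upd t\lesssim1 .
\]
\end{lemma}

\begin{proof}
Put $U(t,y)=\partial_te^{-t\Delta_Y}b(y)$. In bi-Lipschitz coordinates, $\Delta_Y$ is a uniformly elliptic operator in divergence form. The Nash--Moser estimates, for which see \cite{SC}, give $\eta>0$ such that for $0<t\leq1$
\begin{equation}\label{eq:nash}
|U(t,y)|\lesssim t^{-1},\qquad|U(t,y)-U(t,y')|\lesssim t^{-1}\big(\dist(y,y')/\sqrt t\big)^\eta .
\end{equation}
For $t\geq1$, $U$ decays exponentially because $\Delta_Y$ has a spectral gap.

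Call a disc about $y$ \emph{standard} if it is an embedded geodesic disc containing no vertex other than possibly $y$. We claim that if the disc of radius $r\leq1$ about $y$ is standard, then
\begin{equation}\label{eq:disc}
\int_0^{r^2}|U(t,y)|\upd t\lesssim1 .
\end{equation}
Let $2\pi a$ be the total angle at $y$, and let $h_t(\ell)$ be the heat kernel of $\sph^2$. Put $g_t=a^{-1}\chi(\ell/r)h_t(\ell)$, where $\ell$ is the distance to $y$ and $\chi$ is a smooth cutoff, equal to $1$ on $[0,\frac12]$ and supported in $[0,1)$. The error $e_t=(\partial_t+\Delta_Y)g_t$ is supported in $r/2\leq\ell\leq r$. It vanishes at $t=0$, and $\|\partial_te_t\|_{L^1}\lesssim r^{-4}$ for $t\leq r^2$. By Duhamel's formula,
\[
g_t-e^{-t\Delta_Y}(y,\cdot)=\int_0^te^{-\tau\Delta_Y}e_{t-\tau}\upd\tau ,
\]
and the time derivative of the right side is $O(r^{-2})$ in $L^1$. For \eqref{eq:disc} it is thus enough to bound the variation in $t$ of
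\[
\int_Yg_t\,b=\int_{\sph^2}h_t(\ell)\,\chi(\ell/r)\,\overline b(\ell),
\]
where $\overline b(\ell)$ is the mean of $b$ over the circle of radius $\ell$ about $y$. Each radius crosses boundedly many triangles, so $\chi\overline b$ has variation $O(1)$. It is therefore a superposition of indicator functions of concentric discs, with total weight $O(1)$. The integral of $h_t$ over such a disc is decreasing in $t$, because $h_t$ is decreasing in $\ell$. This proves \eqref{eq:disc}.

Now let $y\in Y_0$, let $v$ be a nearest vertex, and put $d=\dist(y,v)$. There is a standard disc about $y$ of radius $r\approx d$, and one about $v$ of radius comparable to $1$. By \eqref{eq:disc} and \eqref{eq:nash}, we have $\int_0^1|U(t,v)|\upd t\lesssim1$, and then
\[
\int_0^1|U(t,y)|\upd t\lesssim1+\int_{r^2}^1|U(t,v)|\upd t+\int_{r^2}^1\Big(\frac d{\sqrt t}\Big)^\eta\frac{\mathrm dt}t\lesssim1 .\qedhere
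\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:link}\textup{(i)}]
By Proposition \ref{prop:bounds}, $u_f(\theta,\theta')=\int f\upd\mu^+_{\theta,\theta'}$ for measures $\mu^+_{\theta,\theta'}$ on $(-1,1]$ of uniformly bounded variation. They are real, since $\tc$ is even in $s$ and $\D^\eps_a(\vt,-s)=\overline{\D^\eps_a(\vt,s)}$. They have the required support by \eqref{eq:causal}. By Proposition \ref{prop:formula}, they satisfy \eqref{eq:modes} for all bounded Borel $k$ vanishing on $(-\infty,-1]$.

Let $b_\theta(\theta')=\mu^+_{\theta,\theta'}((-1,1])$. This is a pointwise limit of functions $u_f(\theta,\theta')$ with $f$ increasing from $0$ to $1$. By Proposition \ref{prop:bounds}, a fixed multiple of $b_\theta$ satisfies the hypotheses of Lemma \ref{lem:heat}. Moreover,
\begin{equation}\label{eq:bmodes}
\int_Yb_\theta\,\varphi=2\pi\varphi(\theta)\int_{-1}^1P_\nu(c)\upd c .
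\end{equation}

We use two classical identities:
\begin{equation}\label{eq:legendre}
\nu(\nu+1)\int_{-1}^1P_\nu(c)\upd c=\frac2\pi\sin\pi\nu,\qquad Q_\nu(x)=\int_0^\infty e^{-t\nu(\nu+1)}q(t,x)\upd t .
\end{equation}
In the second, $q(t,\cosh d)$ is $2\pi$ times the heat kernel of the hyperbolic plane at distance $d$. The identity says that $(2\pi)^{-1}Q_\nu(\cosh d)$ is the kernel of $(\Delta+\nu(\nu+1))^{-1}$ on that plane. In particular $q\geq0$ and $\int_1^\infty q(t,x)\upd x=1$.

Define $\mu^-_{\theta,\theta'}$ to be the measure on $(-\infty,-1)$ with density
\[
\int_0^\infty q(t,-c)\,\partial_t\big(e^{-t\Delta_Y}b_\theta\big)(\theta')\upd t .
\]
Integrating first in $c$ and then applying Lemma \ref{lem:heat}, we get
\[
\|\mu^-_{\theta,\theta'}\|\leq\int_0^\infty\big|\partial_te^{-t\Delta_Y}b_\theta(\theta')\big|\upd t\lesssim1 .
\]
By \eqref{eq:bmodes}, \eqref{eq:legendre}, and \eqref{eq:w}, the integral of this density against $\varphi(\theta')$ is
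\[
-\nu(\nu+1)\,Q_\nu(-c)\cdot2\pi\varphi(\theta)\int_{-1}^1P_\nu=2\pi\varphi(\theta)\,w_\nu(c).
\]
Hence $\mu_{\theta,\theta'}=\mu^+_{\theta,\theta'}+\mu^-_{\theta,\theta'}$ satisfies \eqref{eq:mass} and \eqref{eq:modes}. This completes the proofs of Theorems \ref{thm:domains} and \ref{thm:images}.
\end{proof}

\end{document}
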